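\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Near}{\mathbf{Near}}
\DeclareMathOperator{\rk}{rk}

\title{Rational Points near Manifolds in Function Fields}
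\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the rational points of height at most $H$ within distance $\delta$ of an analytic manifold over $\F_q((t^{-1}))$, with no restriction on $\delta$. If the characteristic is large in terms of $\varepsilon$, then, outside $H^\varepsilon$ hypersurfaces of bounded degree, their number is at most $H^\varepsilon$ times the number predicted by volume. For plane curves, this settles the upper bound in a function field form of Mazur's problem on near misses [Bull. Amer. Math. Soc. \textbf{41} (2004), 307--336].
\end{abstract}
\maketitle

\section{Introduction}
A basic problem in Diophantine approximation is to count the rational points that lie close to a manifold. A bounded region of $\mathbb{R}^N$ contains about $H^{N+1}$ rational points with common denominator at most $H$. One therefore expects about $H^{N+1}\delta^m$ of them within distance $\delta$ of a compact manifold of codimension $m$. For plane curves the prediction is $H^3\delta$, and it is meaningful as long as $\delta\geq H^{-3}$. The following upper bound is due to Huxley, and it was later sharpened by Vaughan and Velani.

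\begin{theorem}[\cite{Hux,VV}]\label{Thm_Huxley}
Let $\mathcal{C}\subset\mathbb{R}^2$ be a compact smooth arc whose curvature does not vanish, and let $\varepsilon>0$. The number of rational points with denominator at most $H$ within distance $\delta$ of $\mathcal{C}$ is
\[
O_{\mathcal{C},\varepsilon}\left(H^{3+\varepsilon}\delta+H^{1+\varepsilon}\right).
\]
\end{theorem}

This agrees with the prediction for $\delta\geq H^{-2}$. We refer to \cite{Hu15} for an asymptotic formula, and to \cite{Ber,Hu20,BY} for higher dimensions. Below $H^{-2}$ the prediction can fail, because a rational curve may follow $\mathcal{C}$ closely. For example, a single conic can carry about $H$ points. Following computations of Elkies \cite{Elk}, Mazur \cite{Maz} raised the problem of counting these \textit{near misses}, and of deciding how far the prediction persists. For upper bounds, the natural question is whether a small number of rational curves accounts for the whole excess.

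The determinant method of Bombieri and Pila \cite{BP} does cover near misses by curves of bounded degree. However, if $\delta$ is a fixed power of $H$, then it uses a fixed positive power of $H$ curves (see for instance \cite{HB}). It reaches $H^\varepsilon$ curves only when $\delta\leq H^{-\lambda}$ with $\lambda$ large in terms of $\varepsilon$, as in Habegger's theorem on definable sets \cite{Hab}. To our knowledge, the predicted bound has not been obtained for $H^{-3}\leq\delta<H^{-2}$ over any global field.

The purpose of this paper is to answer the question over function fields, for every $\delta$ and for manifolds of every dimension. Let $\F_q$ be a finite field of characteristic $p$. We write $\cR=\F_q[t]$, $\cK=\F_q(t)$ and $\cK_\infty=\F_q((t^{-1}))$, with the absolute value $|\alpha|=q^{\deg\alpha}$. The unit ball of $\cK_\infty$ is denoted by $\cO$, and $\|\cdot\|$ is the maximum norm. The \textit{height} of a point of $\cK^N$ is $|b|$, where $b\in\cR$ is the least common denominator of its coordinates.

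Let $N=d+m$ with $d,m\geq1$. We call a map $f:\cO^d\to\cO^m$ \textit{analytic} if its coordinates are power series whose coefficients lie in $\cO$ and tend to zero. For $H\geq1$ and $0<\delta\leq1$, put
\[
\Near_f(H,\delta)=\left\{(\bu,\by)\in\cK^d\times\cK^m\text{ of height at most }H:\ \bu\in\cO^d,\ \|\by-f(\bu)\|\leq\delta\right\}.
\]

\begin{theorem}\label{Thm_Main}
For every $N\geq2$ and $\varepsilon>0$ there are integers $r$, $n_0$ and $p_0$ with the following property. Let $p\geq p_0$, let $f:\cO^d\to\cO^m$ be analytic with $d+m=N$, and let $H=q^n$ with $n\geq n_0$. Then
\begin{enumerate}
\item\label{item_main1} for every $0<\delta\leq1$, all but at most
\[
H^{N+1+\varepsilon}\delta^m
\]
points of $\Near_f(H,\delta)$ lie on a union of at most $H^\varepsilon$ hypersurfaces over $\cK$ of degree at most $r$;
\item\label{item_main2} if $\delta\leq H^{-(N+1)/m}$, then the whole of $\Near_f(H,\delta)$ lies on such a union.
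\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the statement are in order.
\begin{enumerate}
\item The constants depend only on $N$ and $\varepsilon$. In particular, the field $\F_q$ may be fixed while $H\to\infty$, and $f$ may vary with $H$. No curvature or nondegeneracy condition is imposed.
\item For fixed $q$, the quantity $H^{N+1}\delta^m$ is the order of the mean of $\#\Near_{f+\mathbf{c}}(H,\delta)$ over $\mathbf{c}\in\cO^m$.
\item The characteristic has to be large in terms of $\varepsilon$. We show in Proposition \ref{Prop_Lower} that, for $N=2$ and $p\geq7$, both assertions are false when $\varepsilon<2/p$, whatever $r$ is.
\item A compact analytic submanifold of $\cK_\infty^N$ is a finite union of pieces that become graphs of analytic maps after affine changes of variables over $\cK$. These changes distort heights and distances by bounded factors. So the theorem applies to every such manifold, once $H$ is large in terms of the manifold.
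\item We prove upper bounds only. We say nothing about the existence of near misses for a given $f$, and the method does not apply over $\mathbb{Q}$.
\end{enumerate}
\end{remark}

In the plane, the exceptional curves can be taken to be rational. This answers the question above.

\begin{corollary}\label{Cor_Plane}
For every $\varepsilon>0$ there are $r$, $n_0$ and $p_0$ such that the following holds for $p\geq p_0$, $H=q^n$ with $n\geq n_0$, and $0<\delta\leq1$. If $f:\cO\to\cO$ is analytic, then all but at most $H^{3+\varepsilon}\delta$ points of $\Near_f(H,\delta)$ lie on a union of at most $H^\varepsilon$ curves of degree at most $r$, each birational to $\PP^1$ over $\cK$.
\end{corollary}

Let us explain why one can pass the barrier of Theorem \ref{Thm_Huxley} in this setting. The near misses are the $\F_q$-points of a variety with $O(n)$ coordinates, namely the coefficients of the numerators and of the denominator. This variety has degree $e^{O(n)}$, so for large $q$ only the dimensions of its components matter. Its tangent space at a point embeds into the set of vectors of a \textit{Farey lattice} that lie in a box. These lattices were used by Cheung and Chevallier \cite{CC} to study singular vectors, and by Aranov and Kim \cite{AK} over function fields. Since Minkowski's second theorem is an equality here, a component has at most the predicted dimension unless its tangent vectors lie in a proper subspace. Bounding such dimensions through tangent spaces is a familiar idea from the study of rational curves, and it was applied to Waring's problem by Sawin \cite{Saw}; see also \cite{HL}.

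In characteristic zero, a component with degenerate tangent spaces would sweep out a proper subvariety by generic smoothness (compare \cite[Section II.3]{Kol}). This is false in characteristic $p$, and the main work of the paper is to find a substitute. We construct a form of bounded degree that vanishes to order $p$ on a large part of the component, by a dimension count modelled on the algebraicity criteria of Bost \cite{Bos} and of Bogomolov and McQuillan \cite{BM}. B\'ezout's theorem then forces this form to vanish identically in codimension $O(n/\log p)$.

\vspace{.3cm}
In \S\ref{Sec_Pre} we collect the facts that we need on degrees and on lattices. In \S\ref{Sec_Farey} we introduce the variety of near misses and bound its tangent spaces. In \S\ref{Sec_Upper} we deduce Theorem \ref{Thm_Main} and Corollary \ref{Cor_Plane} from a covering result for degenerate families, which is proved in \S\ref{Sec_Deg}. In \S\ref{Sec_Lower} we bound the number of exceptional curves from below.

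\section{Preliminaries}\label{Sec_Pre}
Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\F_q$. Let $k\subset\Omega$ be the algebraic closure of $\F_q$, and put $\cL=\Omega(t)$. We extend $|\alpha|=q^{\deg\alpha}$ to $\Omega((t^{-1}))$. Let $\sigma$ be the automorphism $c\mapsto c^q$ of $\Omega$, extended to $\cL$ by $\sigma(t)=t$. Its fixed field is $\cK$. We write $\Omega[t]_{\leq s}$ for the space of polynomials of degree at most $s$. Unless we say otherwise, closed sets are Zariski closed subsets of affine spaces over $\Omega$.

\subsection{Degrees of affine varieties}
The \textit{degree} of a closed set is the sum of the degrees of its irreducible components. It is multiplicative under products.

\begin{lemma}\label{Lem_Degree}
Let $X\subseteq\Omega^s$ be closed and nonempty, and let $e\geq1$.
\begin{enumerate}
\item\label{item_deg1} If $Y$ is the zero set of a family of polynomials of degree at most $e$, then $\deg(X\cap Y)\leq e^{\dim X}\deg X$.
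\item\label{item_deg2} If $\varphi$ is a polynomial map of degree at most $e$, then $\deg\overline{\varphi(X)}\leq e^{\dim X}\deg X$.
\item\label{item_deg3} We have $\#(X\cap\F_q^s)\leq q^{\dim X}\deg X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is the form of B\'ezout's inequality in \cite[Proposition 2.3]{HS}. For the second, we may assume that $X$ is irreducible. A general linear space of complementary dimension meets $\varphi(X)$ in $\deg\overline{\varphi(X)}$ points. Its preimage in $X$ has at least that many components, and \eqref{item_deg1} applies. The third assertion is \eqref{item_deg1} for the polynomials $x_i^q-x_i$.
\end{proof}

\begin{lemma}\label{Lem_Mult}
Let $X$ be an irreducible closed set and let $\bx$ be a smooth point of $X$. Consider a family of polynomials of degree at most $r$ whose restrictions to $X$ vanish to order at least $p$ at $\bx$. If their common zero set in $X$ has codimension $c$ at $\bx$, then
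\[
p^c\leq r^c\deg X.
\]
\end{lemma}
\begin{proof}
Take $c$ general linear combinations of the polynomials, and $\dim X-c$ general affine functions vanishing at $\bx$. Then $\bx$ is an isolated common zero on $X$. Its intersection multiplicity is at least the product of the orders of vanishing \cite[Theorem 14.9]{Mat}, hence at least $p^c$. By B\'ezout's theorem \cite[Theorem 12.3]{Ful}, it is at most $r^c\deg X$.
\end{proof}

\begin{lemma}\label{Lem_Kpoints}
Let $\mathcal{B}\subseteq(\Omega[t]_{\leq s})^J$ be closed and nonempty. The number of points of $\PP^{J-1}(\cK)\subset\PP^{J-1}(\cL)$ represented by a nonzero element of $\mathcal{B}$ is at most
\[
2^{(2J+1)(s+1)}\,q^{\dim\mathcal{B}+1}\deg\mathcal{B}.
\]
\end{lemma}
\begin{proof}
Represent such a point by $G_0\in\cR^J$ with coprime coordinates. A representative $G\in\mathcal{B}$ equals $gG_0$ with $g\in\Omega[t]$, and both $g$ and $G_0$ have degree at most $s$. Consider
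\[
\left\{(G,g,G_0)\in\mathcal{B}\times\Omega[t]_{\leq s}\times(\Omega[t]_{\leq s})^J:\ G=gG_0\right\}.
\]
By Lemma \ref{Lem_Degree}\eqref{item_deg1}, this set has degree at most $2^{(2J+1)(s+1)}\deg\mathcal{B}$. A nonzero $G$ has finitely many divisors $g$ up to scalars. So every component that contains a point with $G\neq0$ has dimension at most $\dim\mathcal{B}+1$. Project these components to the last factor, and apply Lemma \ref{Lem_Degree}\eqref{item_deg2} and \eqref{item_deg3}.
\end{proof}

\subsection{Geometry of numbers}
A \textit{lattice} is a module $\Lambda=\gamma\,\Omega[t]^N$ with $\gamma\in\mathrm{GL}_N(\Omega((t^{-1})))$, and its determinant is $\det(\Lambda)=|\det\gamma|$. The following theorem holds over an arbitrary field of constants.

\begin{theorem}[Mahler \cite{Mah}; see also \cite{Len}]\label{Thm_Mahler}
Every lattice $\Lambda$ has a basis $\xi_1,\dots,\xi_N$ such that $\prod_i\|\xi_i\|=\det(\Lambda)$ and
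\[
\Big\|\sum_ic_i\xi_i\Big\|=\max_i|c_i|\,\|\xi_i\|\qquad\text{for all }c_1,\dots,c_N\in\Omega[t].
\]
\end{theorem}

\begin{corollary}\label{Cor_Box}
If $\{\bv\in\Lambda:\|\bv\|\leq1\}$ contains $N$ vectors that are linearly independent over $\cL$, then its dimension over $\Omega$ is $N-\log_q\det(\Lambda)$.
\end{corollary}
\begin{proof}
The hypothesis forces $\|\xi_i\|\leq1$ for every $i$. So the dimension is $\sum_i(1-\log_q\|\xi_i\|)$.
\end{proof}

\section{Tangent spaces and Farey lattices}\label{Sec_Farey}
For $h\geq0$, let $\A_h$ be the affine space of all $\bx=(\ba,b)$ such that $\ba\in(\Omega[t]_{\leq h})^N$ and $b\in\Omega[t]$ is monic of degree $h$. Thus $\dim\A_h=(N+1)h+N$. We put $\hat{\bx}=\ba/b\in\cL^N$, and we call $\bx$ \textit{primitive} if $\gcd(\ba,b)=1$. The primitive points form an open set, on which $\bx\mapsto\hat{\bx}$ is injective.

A tangent vector to $\A_h$ is a pair $\tau=(\dot{\ba},\dot{b})$ with $\deg\dot{\ba}\leq h$ and $\deg\dot{b}<h$. The derivative of $\hat{\bx}$ along $\tau$ is
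\begin{equation}\label{Eq_Derivative}
\partial_\tau\hat{\bx}=\frac{\dot{\ba}-\dot{b}\,\hat{\bx}}{b}\in\cL^N.
\end{equation}

\begin{definition}
For a closed set $W\subseteq\A_h$ and $\bx\in W$, let $\rk_{\bx}W$ be the dimension of the $\cL$-span of $\{\partial_\tau\hat{\bx}:\tau\in T_{\bx}W\}$. An irreducible closed set $W\subseteq\A_h$ defined over $k$ is \textit{degenerate} if $\rk_{\bx}W<N$ at a point $\bx$ that is generic over $k$.
\end{definition}

\begin{definition}\label{Def_Variety}
Let $g:\cO^d\to\cO^m$ be a polynomial map of degree at most $e$ with coefficients in $\cO$, where $e\geq1$, and let $\mu\geq0$ be an integer. Write $\bv=(\bv',\bv'')$ for the splitting of a vector into its first $d$ and last $m$ coordinates. We define
\[
V_h(g,\mu)=\left\{\bx\in\A_h:\ \|\hat{\bx}''-g(\hat{\bx}')\|\leq q^{-\mu}\right\}.
\]
\end{definition}

The coordinates of $\Phi(\bx)=b^e(\hat{\bx}''-g(\hat{\bx}'))$ are forms of degree $e$ in $(\ba,b)$ with coefficients in $\cO$. A point $\bx$ lies in $V_h(g,\mu)$ exactly when the coefficients of $t^i$ in $\Phi(\bx)$ vanish for all $i>eh-\mu$. These coefficients are polynomials over $\F_q$ of degree at most $e$ on $\A_h$. Hence $V_h(g,\mu)$ is closed, its components are defined over $k$, and Lemma \ref{Lem_Degree} gives
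\begin{equation}\label{Eq_DegV}
\deg V_h(g,\mu)\leq e^{(N+1)h+N}.
\end{equation}

The \textit{Farey lattice} of a primitive point $\bx$ is
\[
\Lambda_{\bx}=\Omega[t]^N+\Omega[t]\hat{\bx}.
\]
Its quotient by $\Omega[t]^N$ is isomorphic to $\Omega[t]/(b)$. So $\det(\Lambda_{\bx})=|b|^{-1}$, as in \cite[Section 4.2]{AK}.

\begin{proposition}\label{Prop_Dichotomy}
Let $W$ be an irreducible component of $V_h(g,\mu)$ that contains a primitive point. Then either $W$ is degenerate or
\[
\dim W\leq(N+1)h-m\mu+N.
\]
\end{proposition}
\begin{proof}
Let $\bx$ be a generic point of $W$, which is primitive, and let $\tau=(\dot{\ba},\dot{b})\in T_{\bx}W$. By \eqref{Eq_Derivative}, the vector $\bv_\tau=b\,\partial_\tau\hat{\bx}$ lies in $\Lambda_{\bx}$ and satisfies $\|\bv_\tau\|\leq|b|$. If $\bv_\tau=0$, then $b$ divides $\dot{b}$ by primitivity, and so $\tau=0$. Thus $\tau\mapsto\bv_\tau$ is injective.

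Differentiating the equations of $V_h(g,\mu)$ gives $\|\partial_\tau\Phi\|\leq|b|^eq^{-\mu}$. On the other hand,
\[
\partial_\tau\Phi=e\,b^{e-1}\dot{b}\,\big(\hat{\bx}''-g(\hat{\bx}')\big)+b^{e-1}\big(\bv_\tau''-Dg(\hat{\bx}')\bv_\tau'\big),
\]
where $Dg$ is the Jacobian matrix of $g$. The first term has norm at most $|b|^eq^{-\mu}$, and hence so does the second. It follows that $\|\gamma\bv_\tau\|\leq1$, where $\gamma$ is the linear map
\[
\gamma\bv=b^{-1}\Big(\bv',\ t^\mu\big(\bv''-Dg(\hat{\bx}')\bv'\big)\Big).
\]
We have $\det(\gamma\Lambda_{\bx})=q^{m\mu}|b|^{-N-1}=q^{m\mu-(N+1)h}$. If $W$ is not degenerate, then Corollary \ref{Cor_Box} applies to $\gamma\Lambda_{\bx}$, and $\dim T_{\bx}W\leq N+(N+1)h-m\mu$.
\end{proof}

\section{Upper bound}\label{Sec_Upper}
The degenerate components are handled by the next proposition, whose proof occupies \S\ref{Sec_Deg}.

\begin{proposition}\label{Prop_Cover}
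Let $N\geq2$, $\varepsilon>0$ and $E\geq1$. There are $r$, $n_0$ and $p_0$, depending only on $N$, $\varepsilon$ and $E$, such that the following holds for $p\geq p_0$, $n\geq n_0$ and $h\leq n$. If $W\subseteq\A_h$ is degenerate and $\deg W\leq E^n$, then the points $\hat{\bz}$ with $\bz\in W\cap\A_h(\F_q)$ lie on at most $q^{\varepsilon n}$ hypersurfaces over $\cK$ of degree at most $r$.
\end{proposition}

\subsection{Analytic manifolds}
\begin{proof}[Proof of Theorem \ref{Thm_Main} assuming Proposition \ref{Prop_Cover}]
We may assume that $\delta=q^{-\mu_0}$ with an integer $\mu_0\geq0$. Put
\[
\mu=\min\{\mu_0,(N+1)(n+1)\},\qquad\kappa=\Big\lceil\frac{\varepsilon n}{4N}\Big\rceil,\qquad e=\Big\lceil\frac{8N(N+1)}{\varepsilon}\Big\rceil,\qquad E=e^{2N+1}.
\]
Then $e\kappa\geq2(N+1)n\geq\mu$. Divide $\cO^d$ into $q^{d\kappa}$ balls of radius $q^{-\kappa}$. On each ball, let $g$ be the Taylor polynomial of $f$ of degree $e$ at a point of the ball. Its coefficients lie in $\cO$, and $\|f-g\|\leq q^{-e\kappa}\leq q^{-\mu}$ on the ball. Therefore every point of $\Near_f(H,\delta)$ equals $\hat{\bz}$ for a primitive $\F_q$-point $\bz$ of one of the sets $V_h(g,\mu)$ with $0\leq h\leq n$.

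Consider the components of all these sets that contain a primitive point. By \eqref{Eq_DegV}, each has degree at most $E^n$. The sum of their degrees is at most
\[
(n+1)\,q^{d\kappa}E^n\leq q^{\varepsilon n/2}
\]
when $p$ and $n$ are large in terms of $N$ and $\varepsilon$. By Proposition \ref{Prop_Cover} with $\varepsilon/2$ in place of $\varepsilon$, the points coming from degenerate components lie on at most $H^\varepsilon$ hypersurfaces of bounded degree.

By Proposition \ref{Prop_Dichotomy}, every other component has dimension at most $(N+1)n-m\mu+N$. If $\mu<\mu_0$, then this number is negative and there is no such component. If $\mu=\mu_0$, then by Lemma \ref{Lem_Degree}\eqref{item_deg3} these components contribute at most
\[
q^{\varepsilon n/2}\,q^{(N+1)n-m\mu+N}\leq H^{N+1+\varepsilon}\delta^m
\]
points, provided that $n\geq2N/\varepsilon$. This proves \eqref{item_main1}. For \eqref{item_main2}, apply \eqref{item_main1} with $\varepsilon/2$, and pass a hyperplane through each of the at most $H^{\varepsilon/2}$ remaining points.
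\end{proof}

\subsection{Plane curves}
In this subsection $N=2$.

\begin{lemma}\label{Lem_Rational}
Let $Y$ be an irreducible plane curve over $k(t)$. Suppose that there is an irreducible variety $Z\subseteq\A_h$ over $k$, of dimension at least two, consisting of primitive points $\bz$ with $\hat{\bz}\in Y$. Then $Y$ is birational to $\PP^1$ over $k(t)$.
\end{lemma}
\begin{proof}
Let $\mathcal{Y}$ be a smooth projective surface over $k$ with a morphism to $\PP^1$ whose generic fibre is the normalization of the projective closure of $Y$. After shrinking $Z$, the points $\hat{\bz}$ define an algebraic family of pairwise distinct sections $C_{\bz}\cong\PP^1$ of $\mathcal{Y}$. Since $\dim Z\geq2$, the normal bundle of $C_{\bz}$ has two independent sections. So $C_{\bz}^2\geq1$.

The Albanese map of $\mathcal{Y}$ contracts the rational curve $C_{\bz}$. By the Hodge index theorem, a morphism to a projective variety that contracts a curve of positive self-intersection is constant. So the Albanese and Picard varieties of $\mathcal{Y}$ are trivial, and the curves $C_{\bz}$ are linearly equivalent. The generic fibre therefore has two distinct linearly equivalent rational points, and it is isomorphic to $\PP^1$.
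\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Plane}]
Apply Theorem \ref{Thm_Main}\eqref{item_main1} with $\varepsilon/2$, and split the resulting curves into at most $rH^{\varepsilon/2}$ irreducible curves $Y$ over $k(t)$. Suppose that $Y$ contains more than $(n+1)r^{5n}q$ points of $\Near_f(H,\delta)$. This number exceeds $r^2$, and the points lie on $Y\cap\sigma Y$. So $Y=\sigma Y$, that is, $Y$ is defined over $\cK$.

For $h\leq n$, the set $\{\bz\in\A_h:\hat{\bz}\in Y\}$ is cut out by equations of degree at most $r$, so it has degree at most $r^{5n}$. By Lemma \ref{Lem_Degree}\eqref{item_deg3}, for some $h$ it has a component of dimension at least two that contains a primitive point. Lemma \ref{Lem_Rational} shows that $Y$ is birational to $\PP^1$ over $k(t)$. As $Y$ has at most $r^2$ singular points, it has a smooth $\cK$-point. So it is birational to $\PP^1$ over $\cK$.

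We replace each of the other curves by at most $(n+1)r^{5n}q$ lines through its points. For large $p$ and $n$, the total number of curves is at most $H^\varepsilon$.
\end{proof}

\section{Degenerate families}\label{Sec_Deg}
We now prove Proposition \ref{Prop_Cover}. For $0<\eta\leq1$, let $r(\eta)$ be the least integer $r\geq1$ such that
\begin{equation}\label{Eq_ChoiceR}
\binom{r+N}{N}\geq2\Big(\frac{4r}{\eta}+1\Big)^{N-1},
\end{equation}
and let $J(\eta)$ be the corresponding value of the left side. Define
\begin{equation}\label{Eq_Scales}
\eta_N=1,\qquad\eta_{i-1}=\min\left\{\frac{\eta_i}{4},\ \frac{\varepsilon}{4NJ(\eta_i)^2}\right\}\quad(i=N,\dots,1).
\end{equation}
Put $j_i=\lfloor\eta_in\rfloor$. We assume that $n\geq4/\eta_0$, so that $j_i-j_{i-1}\geq\eta_in/2$. The degree bound in Proposition \ref{Prop_Cover} will be $\max_{1\leq i\leq N}r(\eta_i)$.

For the rest of the section, $W$ is as in the proposition, and $\bx=(\ba,b)$ is a generic point of $W$ over $k$. The constants $C_1,C_2,C_3$ depend only on $N$, $\varepsilon$ and $E$.

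\subsection{Slices of equal rank}
Choose $t_1,\dots,t_n\in\Omega$ algebraically independent over $k(\bx)$. For $0\leq j\leq n$, let $k_j$ be the algebraic closure of
\[
k\big(t_1,\dots,t_j,\ \hat{\bx}(t_1),\dots,\hat{\bx}(t_j)\big).
\]
Let $W_j$ be the smallest closed set defined over $k_j$ that contains $\bx$. Then $W=W_0\supseteq W_1\supseteq\cdots$. Each $W_j$ is irreducible, and $\bx$ is generic in it over $k_j$, hence is a smooth point.

\begin{lemma}\label{Lem_Slice}
We have $\dim W_j\geq\dim W-Nj$ and $\deg W_j\leq\deg W$. For $\tau\in T_{\bx}W_j$, the vector $\partial_\tau\hat{\bx}$ vanishes at $t=t_1,\dots,t_j$.
\end{lemma}
\begin{proof}
Over $k$, the field $k_j(\bx)$ has transcendence degree $j+\dim W$, and $k_j$ has transcendence degree at most $j+Nj$. This gives the first inequality.

Let $\Pi$ be the affine subspace of those $(\ba^*,b^*)\in\A_h$ with $\ba^*(t_l)=\hat{\bx}(t_l)\,b^*(t_l)$ for all $l\leq j$. Then $W_j\subseteq W\cap\Pi$, and the last assertion follows from \eqref{Eq_Derivative}. Let $\bz$ be a generic point over $k_j$ of a component of $W\cap\Pi$ that contains $W_j$. The denominator of $\bz$ does not vanish at any $t_l$ with $l\leq j$, because that of $\bx$ does not. So $\hat{\bz}(t_l)=\hat{\bx}(t_l)$, and $k_j(\bz)$ is algebraic over $k(t_1,\dots,t_j,\bz)$. Its transcendence degree over $k$ is therefore at most $j+\dim W$. Hence that component has dimension at most $\dim W_j$, and it equals $W_j$. The degree bound now follows from Lemma \ref{Lem_Degree}\eqref{item_deg1}.
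\end{proof}

Since $W$ is degenerate, the $N+1$ integers $\rk_{\bx}W_{j_0}\geq\dots\geq\rk_{\bx}W_{j_N}$ lie between $0$ and $N-1$. So two consecutive ones agree. Fix such an index $i\geq1$, and write
\[
j=j_{i-1},\quad j'=j_i,\quad\eta=\eta_i,\quad r=r(\eta),\quad J=J(\eta),\quad\rho=\rk_{\bx}W_j=\rk_{\bx}W_{j'}\leq N-1.
\]

\subsection{An auxiliary form}
Let $D=\dim W_j$. Choose coordinate functions $y_1,\dots,y_D$ of $\A_h$ that form a separating transcendence basis of $k_j(W_j)$ over $k_j$. Then the $s_l=y_l-y_l(\bx)$ are local parameters of $W_j$ at $\bx$. Expanding in $s=(s_1,\dots,s_D)$ gives series $\ba(s)$ and $b(s)$ whose coefficients are polynomials in $t$ of degree at most $n$. Put
\[
X(s)=\ba(s)/b(s)\in\cL[[s]]^N.
\]
Let $\ell_1,\dots,\ell_N$ be the linear parts of the coordinates of $X(s)$. On $T_{\bx}W_j=\Omega^D$ we have $(\ell_1(\tau),\dots,\ell_N(\tau))=\partial_\tau\hat{\bx}$. So these linear forms span a space of dimension $\rho$ over $\cL$. After renumbering, $\ell_1,\dots,\ell_\rho$ is a basis.

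\begin{lemma}\label{Lem_Leading}
Let $F$ be a form in $N+1$ variables over $\cL$. If $F(\ba(s),b(s))$ has order $\nu<p$, then its homogeneous part of degree $\nu$ is $Q(\ell_1,\dots,\ell_\rho)$ for a form $Q$ of degree $\nu$ over $\cL$.
\end{lemma}
\begin{proof}
Each minor of the Jacobian matrix $(\partial X_\alpha/\partial s_l)$ is the expansion at $\bx$ of an element of $k_j(W_j)(t)$. Since $\bx$ is generic, a minor that vanishes at $s=0$ vanishes identically. So this matrix has rank $\rho$ over the fraction field of $\cL[[s]]$.

Complete $w_\alpha=X_\alpha(s)-X_\alpha(0)$, for $\alpha\leq\rho$, to a system of formal coordinates $w_1,\dots,w_D$ of $\cL[[s]]$. The rank condition says that $\partial X_\alpha/\partial w_l=0$ for all $\alpha$ and all $l>\rho$. Thus
\[
X_\alpha\in\cL[[w_1,\dots,w_\rho,w_{\rho+1}^p,\dots,w_D^p]].
\]
Modulo terms of degree at least $p$, the series $F(X(s),1)$ is therefore a polynomial in $w_1,\dots,w_\rho$. The lemma follows, because $F(\ba(s),b(s))$ is the product of $F(X(s),1)$ and a unit.
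\end{proof}

\begin{lemma}\label{Lem_Aux}
There is a nonzero form $F$ of degree $r$ in $N+1$ variables over $\Omega[t]$ such that $F(\ba(s),b(s))$ has order at least $p$.
\end{lemma}
\begin{proof}
Let $\mathcal{F}$ be the space of forms of degree $r$ with coefficients in $\Omega[t]_{\leq rn}$. Its dimension over $\Omega$ is $J(rn+1)$. Let $\mathcal{F}_\nu$ be the subspace on which $F(\ba(s),b(s))$ has order at least $\nu$.

Fix $\nu<p$. For $F\in\mathcal{F}_\nu$, let $P_F$ be the homogeneous part of degree $\nu$ of $F(\ba(s),b(s))$. Its coefficients lie in $\Omega[t]_{\leq2rn}$. By Lemma \ref{Lem_Leading}, we have $P_F=Q_F(\ell_1,\dots,\ell_\rho)$ for a form $Q_F$ over $\cL$.

Since $\rk_{\bx}W_{j'}=\rho$, there are $\tau_1,\dots,\tau_\rho\in T_{\bx}W_{j'}$ such that the matrix $M=(\ell_\alpha(\tau_\beta))_{\alpha,\beta\leq\rho}$ is invertible over $\cL$. For variables $\zeta=(\zeta_1,\dots,\zeta_\rho)$, put
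\[
P_F^*(\zeta)=P_F(\zeta_1\tau_1+\dots+\zeta_\rho\tau_\rho)=Q_F(M\zeta).
\]
The $\Omega$-linear map $F\mapsto P_F^*$ has kernel $\mathcal{F}_{\nu+1}$. As $\rho\leq N-1$, the form $P_F^*$ has at most $(\nu+1)^{N-2}$ coefficients, and they lie in $\Omega[t]_{\leq2rn}$. Hence
\begin{equation}\label{Eq_Step}
\dim\mathcal{F}_\nu/\mathcal{F}_{\nu+1}\leq(\nu+1)^{N-2}(2rn+1).
\end{equation}

We claim that $\mathcal{F}_\nu=\mathcal{F}_{\nu+1}$ if $4r/\eta<\nu<p$. Let $j<l\leq j'$. The coefficients of $\ell_1,\dots,\ell_\rho$ lie in $k_j(\bx)(t)$, and $t_l$ is transcendental over $k_j(\bx)$. So these forms are regular at $t=t_l$ and remain independent there. They are thus part of a basis of the linear forms over the local ring of $\Omega[t]$ at $t_l$. Since the coefficients of $P_F$ lie in that ring, so do those of $Q_F$. By Lemma \ref{Lem_Slice}, every entry of $M$ vanishes at $t_l$. Therefore every coefficient of $P_F^*$ is divisible by
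\[
\prod_{j<l\leq j'}(t-t_l)^\nu.
\]
This polynomial has degree $\nu(j'-j)\geq\nu\eta n/2>2rn$. So $P_F^*=0$, which proves the claim.

Summing \eqref{Eq_Step} over the remaining values of $\nu$ and using \eqref{Eq_ChoiceR}, we obtain
\[
\dim\mathcal{F}/\mathcal{F}_p\leq\Big(\frac{4r}{\eta}+1\Big)^{N-1}(2rn+1)<J(rn+1).
\]
Hence $\mathcal{F}_p\neq0$.
\end{proof}

\begin{corollary}\label{Cor_Z}
If $p$ is large in terms of $N$, $\varepsilon$ and $E$, then there is an irreducible closed set $Z$ with $\bx\in Z\subseteq W$ such that $F(\bz)=0$ for all $\bz\in Z$, and such that $c=\dim W-\dim Z$ satisfies
\begin{equation}\label{Eq_Codim}
J^2c\leq\varepsilon n/2.
\end{equation}
\end{corollary}
\begin{proof}
The coefficients of $F(\bz)\in\Omega[t]$ are polynomials of degree at most $r$ in $\bz\in\A_h$. By Lemma \ref{Lem_Aux}, their restrictions to $W_j$ vanish to order at least $p$ at $\bx$. Let $Z$ be a component of largest dimension through $\bx$ of their common zero set in $W_j$. For $p>r$, Lemmas \ref{Lem_Mult} and \ref{Lem_Slice} give
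\[
c\leq Nj+\frac{n\log E}{\log(p/r)}.
\]
By \eqref{Eq_Scales} we have $J^2Nj\leq\varepsilon n/4$. So \eqref{Eq_Codim} holds for large $p$.
\end{proof}

\subsection{A small family of hypersurfaces}
So far we have treated only the generic point of $W$. The next lemma treats all points. For a form over $\Omega[t]$ of degree $r$, we identify the form with the vector of its $J$ coefficients.

\begin{lemma}\label{Lem_Family}
There is a closed cone $\mathcal{A}\subseteq(\Omega[t]_{\leq Jrn})^J$ with
\[
\dim\mathcal{A}\leq Jc+1\qquad\text{and}\qquad\deg\mathcal{A}\leq C_1^n,
\]
such that every $\bz\in W$ is a zero of some nonzero $G\in\mathcal{A}$.
\end{lemma}
\begin{proof}
For $\bz\in\A_h$, let $v(\bz)\in\Omega[t]^J$ be the vector of all monomials of degree $r$ in the $N+1$ entries of $\bz$. Let $U$ be the $\cL$-span of $v(Z)$, and let $\nu=\dim U$. Since $F$ vanishes on $Z$, we have $1\leq\nu<J$.

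We choose inductively affine subspaces $\Pi_1,\dots,\Pi_\nu$ of $\A_h$ of codimension $\dim Z$, and points $\bz_l\in Z\cap\Pi_l$, such that the $v(\bz_l)$ form a basis of $U$. At step $l$, the points $\bz\in Z$ for which $v(\bz)$ depends linearly on $v(\bz_1),\dots,v(\bz_{l-1})$ form a proper closed subset of $Z$. Take $\Pi_l$ generic over a field that contains $k(\bx)$ and over which $Z$ and all previous choices are defined. Then $\Pi_l$ meets $Z$ and misses that subset, so $\bz_l$ exists. Moreover, $W\cap\Pi_l$ has dimension $c$ and degree at most $E^n$.

Select $\nu+1$ of the $J$ monomials so that the corresponding truncations $\bar{v}(\bz_1),\dots,\bar{v}(\bz_\nu)$ remain independent. For points $\bz_1^*,\dots,\bz_\nu^*\in\A_h$, define a form of degree $r$ in the variables $T=(T_0,\dots,T_N)$ by
\[
\Gamma(\bz_1^*,\dots,\bz_\nu^*)(T)=\det\big(\bar{v}(\bz_1^*),\dots,\bar{v}(\bz_\nu^*),\bar{v}(T)\big).
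\]
Its coefficients lie in $\Omega[t]_{\leq Jrn}$, and $\Gamma$ is a polynomial map of degree at most $Jr$. Let $\mathcal{A}$ be the closure of
\[
\left\{\lambda\,\Gamma(\bz_1^*,\dots,\bz_\nu^*):\ \lambda\in\Omega,\ \bz_l^*\in W\cap\Pi_l\right\}.
\]
Then $\dim\mathcal{A}\leq Jc+1$. Since $c\leq(2N+1)n$, Lemma \ref{Lem_Degree}\eqref{item_deg2} gives
\[
\deg\mathcal{A}\leq(Jr+1)^{Jc+1}E^{Jn}\leq C_1^n.
\]

Let $W^*$ be the set of $\bz\in W$ at which some nonzero element of $\mathcal{A}$ vanishes. It is closed, because the projectivization of $\mathcal{A}$ is complete. It is defined over the algebraic closure $k^*$ of the field generated over $k$ by the coefficients of the equations of the $\Pi_l$. These coefficients are algebraically independent over $k(\bx)$, so $\bx$ is still generic in $W$ over $k^*$. The form $\Gamma(\bz_1,\dots,\bz_\nu)$ is nonzero, and it vanishes at $\bx$ because $v(\bx)\in U$. Thus $\bx\in W^*$, and so $W^*=W$.
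\end{proof}

\subsection{Proof of Proposition \ref{Prop_Cover}}
It remains to descend from $\cL$ to $\cK$. Let $\bz\in W\cap\A_h(\F_q)$, and take a nonzero $G\in\mathcal{A}$ with $G(\bz)=0$. Since $\sigma$ fixes $\bz$, all the forms $\sigma^lG$ vanish at $\bz$. Let $\nu\leq J$ be maximal such that $G,\sigma G,\dots,\sigma^{\nu-1}G$ are linearly independent over $\cL$. Their span is stable under $\sigma$. Its basis in reduced row echelon form is unique, so $\sigma$ fixes it. The first element $G_0$ of this basis is therefore a nonzero form over $\cK$ that vanishes at $\bz$.

Consider the $\nu\times J$ matrix with rows $G,\dots,\sigma^{\nu-1}G$. Let $I$ be its set of pivot columns, and let $\Delta\neq0$ be the corresponding minor. By Cramer's rule, the $\alpha$th coefficient of $\Delta G_0$ is obtained from $\Delta$ by replacing the first pivot column with column $\alpha$. Thus
\[
\Delta G_0=\Psi_I(G,\sigma G,\dots,\sigma^{\nu-1}G)\in(\Omega[t]_{\leq J^2rn})^J,
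\]
where $\Psi_I$ is a polynomial map of degree at most $J$ that depends only on $I$.

Let $\mathcal{B}$ be the union, over all nonempty $I\subseteq\{1,\dots,J\}$, of the closures of
\[
\Psi_I\big(\mathcal{A}\times\sigma\mathcal{A}\times\dots\times\sigma^{\#I-1}\mathcal{A}\big).
\]
The set $\mathcal{B}$ does not depend on $\bz$. Each $\sigma^l\mathcal{A}$ is closed and has the same dimension and degree as $\mathcal{A}$. So Lemmas \ref{Lem_Degree} and \ref{Lem_Family} give
\[
\dim\mathcal{B}\leq J(Jc+1)\qquad\text{and}\qquad\deg\mathcal{B}\leq C_2^n.
\]
The point $[G_0]\in\PP^{J-1}(\cK)$ is represented by a nonzero element of $\mathcal{B}$. By Lemma \ref{Lem_Kpoints} and \eqref{Eq_Codim}, the number of possibilities for the hypersurface $G_0=0$ is at most
\[
C_3^n\,q^{J^2c+J+1}\leq C_3^n\,q^{\varepsilon n/2+J+1}.
\]
This is at most $q^{\varepsilon n}$ when $p\geq C_3^{4/\varepsilon}$ and $n\geq4(J+1)/\varepsilon$. There are only $N$ possible values of the index $i$, so all the conditions imposed on $p$ and $n$ depend only on $N$, $\varepsilon$ and $E$. \qed

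\section{Lower bound}\label{Sec_Lower}
Finally, we show that in a fixed characteristic a positive power of $H$ curves may be needed.

\begin{proposition}\label{Prop_Lower}
Let $p\geq7$, $f(u)=u^p$, $0<\varepsilon<2/p$ and $r\geq1$. For $H=q^{p\nu}$ with $\nu$ large, any $H^\varepsilon$ curves of degree at most $r$ miss more than $H^\varepsilon$ points of $\Near_f(H,H^{-3})$.
\end{proposition}
\begin{proof}
Let $b\in\cR$ be monic of degree $\nu$, let $c\in\cR$ be coprime to $b$ with $\deg c<\nu$, and let $a\in\cR$ have degree at most $(p-3)\nu$. The point
\[
(u,y)=\left(\frac{c}{b}+\frac{a}{b^p},\ \frac{c^p}{b^p}\right)
\]
has height at most $H$. It satisfies $|u|\leq1$ and $|y-u^p|=|a/b^p|^p\leq H^{-3}$.

There are $(1-q^{-1})q^{2\nu}\geq H^{2/p}/2$ choices of $c/b$, by \cite[Proposition 2.7]{Ros}. We thus obtain at least $H^{2/p}/2$ horizontal lines, each containing at least $H^{4/p}$ points of $\Near_f(H,H^{-3})$. The given curves have at most $rH^\varepsilon$ components. So for large $\nu$, one of the lines is not a component of any of them. That line meets the curves in at most $rH^\varepsilon$ points, and $H^{4/p}-rH^\varepsilon>H^\varepsilon$.
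\end{proof}

\begin{remark}
The derivative of $u^p$ vanishes identically. We do not know whether a curvature hypothesis would allow every $\varepsilon>0$ over a fixed field.
\end{remark}

\end{document}
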